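# The Kähler–Ricci flow past singularities and the null locus of a big class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Kähler–Ricci flow on any compact Kähler manifold continues canonically for as long as its class is big. At each time it is a smooth Kähler metric exactly off the null locus of that class. The existence and regularity theorem proves a conjecture of Boucksom and Tsuji, and it also holds for twisted flows on Hermitian manifolds. To identify the singular set, we prove the conjecture of Collins and Tosatti that the non-Kähler locus of a pseudoeffective class equals its null locus.

## 1. Results

Let $X$ be a compact connected complex manifold of dimension $n$ with a Hermitian metric $\omega$, and write $dd^c=i\partial\bar\partial$. For a smooth real $(1,1)$-form $\theta$, not necessarily closed, put
$$\phi_\theta=\sup\{v\in \mathrm{PSH}(X,\theta):v\le0\}.$$
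Call a quasi-psh function *tame* if its polar set is a proper analytic subset, possibly empty, outside which it is smooth. The form $\theta$ is *big* if $\theta+dd^c\psi\ge\varepsilon\omega$ for some tame $\psi$ and some $\varepsilon>0$. Let $E(\theta)$ be the intersection of the polar sets of all such $\psi$. For closed $\theta$ this is the non-Kähler locus $E_{nK}([\theta])$.

### The flow

Let $\chi$ be any smooth real $(1,1)$-form, and set
$$\theta_t=\omega+t\chi,\qquad T=\sup\{t>0:\theta_t\text{ is big}\}.$$
Let $f=\psi^+-\psi^-$, where $\psi^\pm$ are tame and $e^{-\psi^-}\in L^p$ for some $p>1$. Let $D$ be the union of their polar sets. Consider
$$\dot\varphi=\log\frac{(\theta_t+dd^c\varphi)^n}{\omega^n}-f,\qquad \theta_t+dd^c\varphi>0,\qquad \varphi_0=0.\tag{1}$$
A *solution on $[0,S]$* is a family $\varphi_t\in\mathrm{PSH}(X,\theta_t)$ with two properties:

- $\phi_{\theta_t}-C\le\varphi_t\le\phi_{\theta_t}+C$ for a constant $C$ independent of $t$.
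- For some proper analytic set $Y\supset D$, the function $\varphi$ is continuous on $(X\setminus Y)\times[0,S]$, smooth there for $t>0$, and satisfies (1).

**Theorem A.** *There is a unique family $(\varphi_t)_{0\le t<T}$ that is a solution on $[0,S]$ for every $S<T$. It is smooth in space and time, and satisfies (1), on the open set*
$$\{(x,t):0<t<T,\ x\notin D\cup E(\theta_t)\}.$$

The sets $E(\theta_t)$ increase with $t$. If $f$ is smooth, uniqueness shows that $\varphi$ extends the classical solution.

For $\chi=-\mathrm{Ric}(\omega)$ and $f=0$, the family $\omega(t)=\theta_t+dd^c\varphi_t$ is the Kähler–Ricci flow, or the Chern–Ricci flow if $d\omega\neq0$. If $\omega$ is Kähler and $K_X$ is pseudoeffective, then $T=\infty$. On every bounded time interval, the closed positive currents $e^{-s}\omega(e^s-1)$ are then Kähler metrics solving the normalized flow on a fixed Zariski open set. This is the conjecture of Boucksom–Tsuji [BT, Conjecture 1], as stated in the introduction of [Tô].

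### The null locus

Now let $\omega$ be Kähler and let $\alpha\in H^{1,1}(X,\mathbb R)$ be pseudoeffective. For an irreducible analytic set $V$ of dimension $k>0$, put
$$m_V(\varepsilon)=\sup_\Theta\int_{V_{\rm reg}}\big\langle(\Theta|_{V_{\rm reg}})^k\big\rangle .$$
Here $\Theta$ runs over the closed positive currents in $\alpha+\varepsilon[\omega]$ whose potentials are not identically $-\infty$ on $V$. Brackets denote the non-pluripolar product, and $\sup\emptyset=0$.

The *numerical restricted volume* $\langle\alpha^k\rangle_{X|V}$ is the limit as $\varepsilon\downarrow0$ of the same supremum over currents with analytic singularities. The *null locus* $\mathrm{Null}(\alpha)$ is the union of the $V$ for which it vanishes.

**Theorem B.** *Every irreducible component $V$ of $E_{nK}(\alpha)$ has positive dimension and satisfies $\lim_{\varepsilon\downarrow0}m_V(\varepsilon)=0$. Consequently*
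$$E_{nK}(\alpha)=\mathrm{Null}(\alpha).$$

This proves Conjecture 1.1 of Collins–Tosatti [CT2]. It also shows that Theorem A is sharp in the Kähler case.

**Corollary C.** *Suppose $\omega$ is Kähler, $\chi$ is closed and $f$ is smooth. For each $t<T$, the current $\theta_t+dd^c\varphi_t$ is a Kähler metric near $x$ if and only if $x\notin\mathrm{Null}([\theta_t])$. For $t\ge T$, no closed positive current in $[\theta_t]$ is a Kähler metric on a nonempty open set.*

### Previous results

*The flow.* The smooth flow exists until its class leaves the Kähler cone [TZ], and [TW2] gives the Hermitian analogue. Collins–Tosatti [CT1] identified the singular set at this first singular time. For projective manifolds with rational initial class, Song–Tian [ST] continued the flow using the minimal model program. Tô [Tô] and Dang [Da] constructed viscosity and pluripotential flows in big classes, and proved continuity but not smoothness on the ample locus. Guyett–Mc Gowan [GM] recently proved smoothness on the ample locus for the *elliptic* equation in a big class, using Dirichlet problems on an exhaustion.

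The recent Kähler minimal model program [HX] may offer another route to the untwisted Kähler case. Theorem A uses no birational geometry. It covers non-closed forms, and every big class occurs as some $[\theta_t]$, including classes with no Zariski decomposition.

*The null locus.* The algebraic model of Theorem B is due to Ein–Lazarsfeld–Mustaţă–Nakamaye–Popa [ELMNP]. Collins–Tosatti proved it for nef classes [CT1] and for classes with a Zariski decomposition [CT2]. Witt Nyström [WN2] and Vu [Vu] proved it for divisorial components; see also [To, Corollary 1.3]. To my knowledge, components of higher codimension had remained open for general big classes.

### Method

Păun [P], extending an argument of Tsuji, proves a Laplacian estimate in semipositive big classes with two devices. A Kähler current with poles serves as a barrier, and the Hessian of $\psi^-$ is absorbed into the linearized operator.

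A class that is not nef has no Kähler approximations on which to run this argument. We instead add a *non-closed* semipositive form supported near the poles of the barrier. Its derivatives blow up, but they enter the estimate divided by the trace, so the barrier absorbs them too.

The resulting estimate has the shape $\log\mathrm{tr}_\omega g\lesssim(\varphi-\text{barrier})/\varepsilon$, where $\varepsilon$ is the positivity of the barrier. Theorem B rests on an order-zero version of it for envelopes (Lemma 2). That version tells us in how thin a neighbourhood of $V$ the gluing of [CT1] can be carried out.

## 2. Quoted results

Besides basic pluripotential theory, Kiselman's minimum principle, and the $L^2$ theorems of Hörmander and Ohsawa–Takegoshi, we use the following facts.

**(F1)** If $\psi$ is quasi-psh and $\theta+dd^c\psi\ge2\varepsilon\omega$, there is a tame $\psi'\ge\psi$ with analytic singularities such that $\theta+dd^c\psi'\ge\varepsilon\omega$ [De]. A big class contains a Kähler current with analytic singularities whose polar set is exactly $E_{nK}$ [B2, Theorem 3.17].

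**(F2)** Every proper analytic set is the polar set of a tame function $\ell\le0$ with $e^\ell\in C^\infty(X)$ [DP, Lemma 2.1 and its proof].

**(F3)** Suppose smooth functions $F_j\ge1$ converge in $L^p$, with $p>1$. Then there are a constant $C$ and smooth $\omega$-psh functions $v_j$ with $0\le v_j\le C$ and $(\omega+dd^cv_j)^n\ge C^{-1}F_j\omega^n$. This is due to Yau and Kołodziej in the Kähler case; see [TW1] and [KN, §5] in general.

**(F4)** For smooth solutions of the equation in (1) with smooth data on an open set, bounds $|\varphi|\le C$ and $C^{-1}\omega\le\theta_t+dd^c\varphi\le C\omega$ imply interior bounds on all derivatives for $t>0$. This is the parabolic Evans–Krylov estimate [TWWY, §5], [Ch], followed by Schauder theory.

For the last two facts, let $V$ be a compact Kähler manifold of dimension $k$ and let $\theta$ be closed. Write $\mathcal M(u)=\int_V\langle(\theta+dd^cu)^k\rangle$.

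**(F5)** If $u,v$ are $\theta$-psh and $u\le v+C$, then $\mathcal M(u)\le\mathcal M(v)$ [WN1]. The volume, which equals $\mathcal M(\phi_\theta)$ for big $\theta$, is continuous on the pseudoeffective cone and positive exactly on big classes [B1], [BEGZ].

**(F6)** Let $u\le v$ be $\theta$-psh with $\mathcal M(u)>0$. If $b>0$ and $(1+b)^k\big(1-\mathcal M(u)/\mathcal M(v)\big)<1$, there is a $\theta$-psh function $h\not\equiv-\infty$ with $h+bv\le(1+b)u$ [DDL, Lemma 4.3].

## 3. Proof of Theorem A

Fix $S<T$ and a tame $\psi\le0$ with $\theta_S+dd^c\psi\ge2\varepsilon\omega$, where $0<\varepsilon\le1/2$. By convexity,
$$\theta_t+\tfrac tS\,dd^c\psi\ge2\varepsilon\omega\qquad(0\le t\le S).\tag{2}$$
Let $Y=D\cup\{\psi=-\infty\}$, and take $\ell$ for $Y$ from (F2). Subtracting a common constant, assume $\psi^\pm\le0$. Choose $C_0\ge1$ such that $\chi$, $dd^c\ell$ and $dd^c\psi^\pm$ are all $\ge-C_0\omega$. In this section, constants are independent of the index $j$.

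### Step 1. Approximation by non-closed forms

Let $\mu$ be a smooth convex function with $\mu(s)=0$ for $s\le-1$ and $\mu(s)=s$ for $s\ge1$. For $j\ge1$ put
$$\psi_j^\pm=\mu(\psi^\pm+j)-j,\qquad f_j=\psi_j^+-\psi_j^-.$$
The functions $\psi_j^\pm$ are smooth and $C_0\omega$-psh, and $\psi^\pm\le\psi_j^\pm\le0$.

Let $\xi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define smooth forms
$$\chi_j=\chi+C_0\,\xi(\ell+j)\,\omega,\qquad\theta_{t,j}=\omega+t\chi_j.$$
On each compact subset of $X\setminus Y$ we have $\chi_j=\chi$ and $f_j=f$ for large $j$. Since $e^\ell$ is smooth,
$$\theta_t\le\theta_{t,j}\le C\omega,\qquad|\nabla\theta_{t,j}|+|\nabla^2\theta_{t,j}|\le CM,\qquad M:=e^{-2\ell}\ge1.\tag{3}$$

On $\{\ell\le-j\}$ we have $\theta_{S,j}\ge\omega$. Choose $i$ so large that this set contains $\{\psi\le1-i\}$. Then $\sigma_j=\mu(\psi+i)-i$ is smooth, and
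$$\theta_{S,j}+dd^c\sigma_j\ge\mu'\,(\theta_{S,j}+dd^c\psi)+(1-\mu')\,\theta_{S,j}\ge2\varepsilon\omega .$$
Hence (1) with data $(\chi_j,f_j)$ has a smooth solution on $X\times[0,S]$. This is [TW2, Theorem 1.2], whose proof allows any smooth $\chi$. It also follows from short-time existence, (F4), and Steps 2–5 below, applied for fixed $j$ to the smooth data $(\chi_j,f_j,\sigma_j)$ with $Y=\emptyset$.

Until Step 6, $\varphi$ denotes this smooth solution. Write
$$g=\theta_{t,j}+dd^c\varphi,\qquad u=\mathrm{tr}_\omega g,\qquad\Lambda=\mathrm{tr}_g\omega,\qquad\Box=\partial_t-\Delta_g,$$
where $\Delta_g=\mathrm{tr}_g\,dd^c$. Note that $u\Lambda\ge1$.

### Step 2. Bounds on the potential

We claim that
$$\phi_{\theta_t}-C\le\varphi_t\le C.\tag{4}$$

At a spatial maximum of $\varphi+t\psi_j^+$ we have $g\le C\omega$. There
$$\partial_t(\varphi+t\psi_j^+)=\log(g^n/\omega^n)+\psi_j^-\le C.$$
Hence $\varphi\le C-S\psi^+$ everywhere. Since $\psi^+$ is integrable and $dd^c\varphi\ge-C\omega$, the sub-mean value inequality gives $\varphi\le C$.

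For the lower bound, take $v_j$ from (F3) with $F_j=e^{-\psi_j^-}$. Fix $s\in(0,S]$. For $0\le t<s$ consider the upper semicontinuous function
$$\underline\varphi=\tfrac ts\phi_{\theta_s}+\big(1-\tfrac ts\big)v_j+n\int_0^t\log\big(1-\tfrac rs\big)\,dr-C_1(1+t),$$
whose first term is read as $0$ when $t=0$. For large $C_1$ it is negative at $t=0$.

Suppose $\underline\varphi-\varphi$ has a positive maximum on $X\times[0,s']$ for some $s'<s$. At that point $t>0$, and $\phi_{\theta_s}$ is finite and is touched from above by a smooth function. Since $\theta_{t,j}\ge(1-t/s)\omega+(t/s)\theta_s$, it follows that $g\ge(1-t/s)(\omega+dd^cv_j)$ there. So
$$\dot\varphi\ge n\log(1-t/s)-C,\qquad\text{while}\qquad\partial_t\underline\varphi\le n\log(1-t/s)-C_1.$$
This is impossible if $C_1>C$. Thus $\underline\varphi\le\varphi$, and letting $t\to s$ proves (4).

### Step 3. The barrier

Put $\delta=\varepsilon/(2C_0)$ and $P=C_0\omega+dd^c\psi_j^-\ge0$. By (2) and (4), $\varphi\ge\frac tS\psi-C$. So for a suitable $C_2$,
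$$w:=\varphi-\tfrac tS\psi-\delta\ell-\delta\psi_j^-+C_2\ \ge\ 1-\delta\ell-\delta\psi_j^-.\tag{5}$$
In particular $w\to+\infty$ near $Y$, uniformly in $t$. On $X\setminus Y$, (2) and $\psi\le0$ give
$$\Box w\ge\dot\varphi-n+\varepsilon\Lambda+\delta\,\mathrm{tr}_gP.\tag{6}$$

### Step 4. The Laplacian estimate

**Lemma 1.** *On $X\setminus Y$,*
$$\Box\log u\le\mathrm{tr}_gP+C\Big(1+\frac Mu\Big)\Lambda+C\,\frac Mu\,|\partial\log u|_g\,\Lambda^{1/2}.$$

*Proof.* At a given point, choose coordinates with $\omega_{k\bar l}=\delta_{kl}$, $g_{k\bar l}=\lambda_k\delta_{kl}$ and $\partial_i\omega_{k\bar k}=0$ for all $i,k$. A quadratic change of coordinates with bounded coefficients achieves the last condition [GL, Lemma 2.1]. Since $g-\theta_{t,j}=dd^c\varphi$, (3) gives
$$\partial_ig_{k\bar l}=\partial_kg_{i\bar l}+O(M),\qquad\partial_i\partial_{\bar i}g_{k\bar k}=\partial_k\partial_{\bar k}g_{i\bar i}+O(M).$$
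Therefore
$$\begin{aligned}\partial_i\partial_{\bar i}u&=\sum_k\partial_i\partial_{\bar i}g_{k\bar k}+2\,\mathrm{Re}\sum_{k\ne l}\partial_{\bar i}\omega^{k\bar l}\,\partial_ig_{k\bar l}+O(u)\\&\ge\sum_k\partial_k\partial_{\bar k}g_{i\bar i}-\sum_{k\ne l}\frac{|\partial_kg_{i\bar l}|^2}{\lambda_l}-C(u+M).\end{aligned}$$
Divide by $\lambda_i$, sum over $i$, and use the identity
$$\Delta_\omega\log\det g=\sum_{i,k}\frac{\partial_k\partial_{\bar k}g_{i\bar i}}{\lambda_i}-\sum_{i,k,l}\frac{|\partial_kg_{i\bar l}|^2}{\lambda_i\lambda_l}.$$
The result is
$$\Delta_gu\ge\Delta_\omega\log\frac{g^n}{\omega^n}+\sum_{i,k}\frac{|\partial_kg_{i\bar k}|^2}{\lambda_i\lambda_k}-C(u+M)\Lambda.$$
We have $\sum_k\partial_kg_{i\bar k}=\partial_iu+O(M)$. By Cauchy–Schwarz, the middle term is therefore at least
$$u^{-1}\big(|\partial u|_g^2-CM|\partial u|_g\Lambda^{1/2}\big).$$
Finally, the equation gives
$$\dot u\le\Delta_\omega\log(g^n/\omega^n)+C+\mathrm{tr}_\omega P.$$
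As in [P], $\mathrm{tr}_\omega P\le u\,\mathrm{tr}_gP$ because $P\ge0$. Insert these bounds in $\Box\log u=\Box u/u+|\partial u|_g^2/u^2$. ∎

Let $H=\log u-Aw-\log w$, with $A\ge2/\delta$ to be fixed. By (5),
$$Aw\ge-2\ell-2\psi_j^-.\tag{7}$$
The function $H$ attains its maximum on $(X\setminus Y)\times[0,S]$. If this happens at $t=0$, then $H\le\log n$. If $u\le(A+1)Mw$ at the maximum, then $H\le\log(A+1)$ by (7).

In the remaining case, $t>0$ and $u>(A+1)Mw$ at the maximum. There $\partial\log u=a\,\partial w$, with $a=A+1/w\in[A,A+1]$. The last term in Lemma 1 is thus at most $|\partial w|_g^2/w^2+C\Lambda$. Since $\Box\log w=\Box w/w+|\partial w|_g^2/w^2$, we obtain
$$0\le\Box H\le\mathrm{tr}_gP+C_3\Lambda-a\,\Box w,$$
with $C_3$ independent of $A$.

Fix $A$ so that also $A\varepsilon\ge1+\max(C_0,C_3)$. Then (6) gives $0<\Lambda\le a(n-\dot\varphi)$, and hence
$$u\le n\Lambda^{n-1}\frac{g^n}{\omega^n}\le C(n-\dot\varphi)^{n-1}e^{\dot\varphi}\,e^{-\psi_j^-}\le Ce^{-\psi_j^-}.$$
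By (7), $H\le C$ in this case too. We have proved
$$u\le Cwe^{Aw}\quad\text{on }(X\setminus Y)\times[0,S].\tag{8}$$

### Step 5. A lower bound for the volume form

The function $K=\dot\varphi+Aw$ attains its minimum on $(X\setminus Y)\times[0,S]$. At $t=0$ we have $\dot\varphi\ge\psi_j^-$, so $K\ge0$ by (7).

Suppose the minimum has $t>0$. Since $\Box\dot\varphi=\mathrm{tr}_g\chi_j\ge-C_0\Lambda$, (6) gives $\Lambda\le Aq$ there, where $q=n-\dot\varphi$. The arithmetic–geometric mean inequality yields
$$q-n-f_j=\log\frac{\omega^n}{g^n}\le n\log\frac{Aq}n\le\frac q2+C.$$
So $q\le C-2\psi_j^-$, and $K\ge-C$ by (7). Thus
$$\dot\varphi\ge-C-Aw\quad\text{on }(X\setminus Y)\times[0,S].\tag{9}$$

### Step 6. Existence and uniqueness

On compact subsets of $X\setminus Y$, the function $w$ is bounded uniformly in $j$ and $t$. By (8) and (9), $g$ is uniformly equivalent to $\omega$ there, and $\dot\varphi$ is bounded. By (F4), a subsequence converges locally uniformly on $(X\setminus Y)\times[0,S]$, and smoothly for $t>0$.

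The limit satisfies (1) and (4). Being bounded above, each $\varphi_t$ extends across $Y$ as a $\theta_t$-psh function, and so $\varphi_t\le\phi_{\theta_t}+C$. It is therefore a solution on $[0,S]$.

Let $\varphi,\varphi'$ be two solutions on $[0,S]$, and enlarge $Y$ so that it serves for both. Take a tame $\omega$-psh function $\ell'\le0$ with polar set $Y$. For $0<\sigma<1$ and $t\le(1-\sigma)S$ put
$$\varphi_t^\sigma=(1-\sigma)\varphi'_{t/(1-\sigma)}+\sigma\ell'+\big(n\log(1-\sigma)-\sigma\big)t.$$
Since $\theta_t=(1-\sigma)\theta_{t/(1-\sigma)}+\sigma\omega$, off $Y$ we have $\theta_t+dd^c\varphi^\sigma>0$ and
$$\dot\varphi^\sigma\le\log\frac{(\theta_t+dd^c\varphi^\sigma)^n}{\omega^n}-f-\sigma.$$
The first term of $\varphi^\sigma_t$ is $\theta_t$-psh and uniformly bounded above, hence at most $\varphi_t+C$. Thus $\varphi^\sigma-\varphi\le\sigma\ell'+C$, and $\varphi^\sigma-\varphi$ attains its maximum off $Y$. The differential inequality forces this maximum to occur at $t=0$, so $\varphi^\sigma\le\varphi$. Letting $\sigma\to0$ and exchanging the two solutions gives $\varphi=\varphi'$.

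Consequently the solutions obtained from different pairs $(S,\psi)$ agree. If $0<t<T$ and $x\notin D\cup E(\theta_t)$, choose $\psi$ for $\theta_t$ with $\psi(x)>-\infty$. The same $\psi$ works for some $S\in(t,T)$, so $\varphi$ is smooth and satisfies (1) near $(x,t)$. This proves Theorem A. ∎

## 4. Two regularization lemmas

From now on $\omega$ is Kähler, $\theta$ is a closed form in a big class $\alpha$, and $\phi_\varepsilon:=\phi_{\theta+\varepsilon\omega}$. We write $d$ for the distance and $\mathbb B(y,r)$ for metric balls.

We use finite families of charts $U_j\simeq\{|z|<4\}$ that extend past their closures, and we put $U_j^r=\{|z|<r\}$. Fix cutoffs $0\le\zeta_j\le1$, compactly supported in $U_j^2$ and equal to $1$ on $U_j^1$, with $dd^c\zeta_j\ge-C_*\omega$.

**Richberg gluing.** Let $O\subset\bigcup U_j^1$ be open and let $\vartheta$ be a smooth form. Suppose the functions $w_j$ are $\vartheta$-psh on $O\cap U_j^2$, and $w_j\le w_l+a$ on all overlaps. Then
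$$w(x)=\max_{j:\,x\in U_j^2}\big(w_j(x)+a\zeta_j(x)\big)$$
is $(\vartheta+C_*a\omega)$-psh on $O$, and $w_j\le w\le w_j+2a$. Indeed, near a point of $\partial U_j^2\cap U_l^1$, the $j$-th term is dominated by the $l$-th.

The next lemma is the order-zero analogue of (8), with $\phi_\varepsilon$ as the barrier for $\phi_{2\varepsilon}$. The use of Kiselman's transform on envelopes comes from Berman–Demailly [BD].

**Lemma 2.** *There is $B\ge1$ with the following property. For each $\varepsilon\in(0,1]$ there are a $1$-Lipschitz function $\tau:X\to[0,1]$ and a constant $C$ such that*
$$\log\tau\ge-\frac{2B}\varepsilon(\phi_{2\varepsilon}-\phi_\varepsilon)-C\qquad\text{where }\phi_\varepsilon>-\infty,\tag{10}$$
$$\phi_\varepsilon(x)\le\phi_{2\varepsilon}(z)-\varepsilon\log\tau(y)+C\qquad\text{for }x,z\in\mathbb B(y,\tau(y)/2).\tag{11}$$

*Proof.* Let the $U_j^1$ cover $X$. Choose potentials $h_j$ of $\theta+\varepsilon\omega$ on $U_j$ that are Lipschitz uniformly in $\varepsilon$, and put $u_j=\phi_\varepsilon+h_j$. For $0<c\le1$ and $x\in U_j^2$ define
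$$g_j(x,t)=\sup_{|x'-x|\le t}u_j(x'),\qquad K_j(x)=\inf_{0<t<c}\big(g_j(x,t)-c\log t\big).$$
The function $g_j$ is nondecreasing and convex in $\log t$. By Kiselman's minimum principle $K_j$ is psh, and clearly $K_j\ge u_j$.

There is a fixed $L\ge1$ such that, for $x\in U_j^2\cap U_l^2$ and $t\le1$, the ball of radius $t/L$ about $x$ in chart $j$ lies in the ball of radius $t$ in chart $l$. Hence
$$g_j(x,t/L)-h_j(x)\le g_l(x,t)-h_l(x)+C't.$$
It follows that $K_j-h_j\le K_l-h_l+(C'+\log L)c$, with $C'$ independent of $\varepsilon$ and $c$. Put $B=1+C_*(C'+\log L)$ and $c=\varepsilon/B$. Richberg gluing of the $K_j-h_j$ gives a $(\theta+2\varepsilon\omega)$-psh function on $X$. Therefore
$$K_j-h_j\le\phi_{2\varepsilon}+C\quad\text{on }U_j^2.\tag{12}$$

Let $\phi_\varepsilon(y)>-\infty$, and choose $j$ with $y\in U_j^1$. Put $\nu=1+(K_j(y)-u_j(y))/c\ge1$. There is $t\in(0,c)$ with $g_j(y,t)-c\log t\le u_j(y)+c\nu$. Hence
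$$t\ge e^{-\nu},\qquad g_j(y,t)\le u_j(y)+c\nu.$$
Let $s=\frac12te^{-\nu}$ and $|z-y|\le s$. Then
$$g_j(z,s)\ge u_j(y),\qquad g_j(z,t/2)\le u_j(y)+c\nu.$$
So the slope of $g_j(z,\cdot)$ between $\log s$ and $\log(t/2)$ is at most $c$. By convexity, $g_j(z,t')-c\log t'$ is nonincreasing for $t'\le s$. For $t'\ge s$ it is at least $u_j(y)$. Thus $K_j(z)\ge u_j(y)$, and
$$u_j(x)\le K_j(z)+c\nu\qquad\text{whenever }|x-y|,\,|z-y|\le s.$$

Put $r(y)=r_0e^{-2\nu}$, where $r_0\in(0,1)$ is a fixed constant so small that this coordinate ball contains $\mathbb B(y,r(y))$. Put $r=0$ where $\phi_\varepsilon=-\infty$. By (12), $r$ satisfies (10), and
$$\phi_\varepsilon(x)\le\phi_{2\varepsilon}(z)-\varepsilon\log r(y)+C\qquad\text{for }x,z\in\mathbb B(y,r(y)).$$

Finally let $\tau(y)=\sup_{y'}\big(r(y')-d(y,y')\big)$. This function is $1$-Lipschitz and $r\le\tau\le1$, so (10) holds. If $\tau(y)>0$, choose $y'$ with $r(y')-d(y,y')\ge\tau(y)/2$. Then $\mathbb B(y,\tau(y)/2)\subset\mathbb B(y',r(y'))$ and $r(y')\ge\tau(y)/2$, which gives (11). ∎

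The second lemma is a version of Demailly's approximation [De].

**Lemma 3.** *Let $(V,\omega)$ be a compact connected Kähler manifold of dimension $k$. There is $B'$ with the following property. For every smooth closed form $\vartheta$, every $R\in\mathrm{PSH}(V,\vartheta)$ and every real $N\ge1$, there is a $(\vartheta+\frac{B'}N\omega)$-psh function $Q\le0$ such that $e^{NQ}$ is Lipschitz, $\{Q=-\infty\}$ is a proper analytic set, and for some $C$,*
$$Q(y)\le\sup_{\mathbb B(y,t)}R-\frac kN\log t+C\qquad(y\in V,\ 0<t\le1).\tag{13}$$

*Proof.* Take charts on $V$ with the $U_j^1$ covering $V$, and potentials $h_j$ of $\vartheta$. Define
$$w_j=\frac1N\log\sup\Big\{|F|:F\in\mathcal O(U_j),\ \int_{U_j}|F|^2e^{-2N(R+h_j)}\le1\Big\}-h_j.$$
This function is $\vartheta$-psh. Its polar set is analytic, and is proper by Ohsawa–Takegoshi. The mean value inequality gives (13) for $w_j$ on $U_j^2$. The competing $F$ are uniformly bounded on $U_j^3$, so $e^{Nw_j}$ is Lipschitz on $U_j^2$.

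Let $y\in U_j^2\cap U_l^2$. On a ball of fixed radius about $y$, write $h_l-h_j=\mathrm{Re}\,H$ with $H$ holomorphic. Let $\xi$ be a cutoff in this ball, equal to $1$ on the half ball. Given a competitor $F$ on $U_j$, solve $\bar\partial v=Fe^{NH}\bar\partial\xi$ on $U_l$ by Hörmander's theorem, with the weight
$$2N(R+h_l)+2k\log|z-y|.$$
The weight forces $v(y)=0$. The holomorphic function $\xi Fe^{NH}-v$ has norm at most $C'$ for the weight $2N(R+h_l)$, where $C'\geq 1$ depends only on the charts. Hence $w_j(y)\le w_l(y)+N^{-1}\log C'$. Richberg gluing, followed by subtraction of a constant, gives $Q$. ∎

## 5. Proof of Theorem B

**Proposition 4.** *Let $V\subsetneq X$ be a compact connected submanifold of dimension $k>0$, with $m_0:=\lim_{\varepsilon\downarrow0}m_V(\varepsilon)>0$. Suppose $\alpha$ contains a Kähler current $\theta+dd^c\psi$ with analytic singularities whose polar set lies in $V\cup W$, where $W$ is analytic and $V\not\subset W$. Then $\alpha$ contains a Kähler current whose potential is bounded near each point of $V$ outside a proper analytic subset of $V$.*

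*Proof.* Rescaling $\omega$ and shifting $\psi$, assume $\theta+dd^c\psi\ge\omega$ and $\psi\le0$. Adding a point to $W$, assume $W\neq\emptyset$. By Łojasiewicz's inequality, there is $a>0$ with
$$\psi\ge a\log d(\cdot,V\cup W)-C.\tag{14}$$
Take $\ell$ for $W$ from (F2). Then $\ell\le\log d(\cdot,W)+C$.

Write $u_\varepsilon=\phi_\varepsilon|_V$. The function $m_V$ is nondecreasing, so $u_\varepsilon\not\equiv-\infty$ for every $\varepsilon>0$. By (F5), the mass of $u_\varepsilon$ with respect to $\theta+\varepsilon\omega$ equals $m_V(\varepsilon)\ge m_0$.

**Step 1. Uniform positivity on $V$.** We claim there is $\eta>0$ such that, for every $\varepsilon\in(0,1]$, some quasi-psh $w_\varepsilon\le u_\varepsilon$ on $V$ satisfies
$$\theta+\varepsilon\omega+dd^cw_\varepsilon\ge\eta\omega.$$
The argument follows [DX].

By (F5), $\alpha|_V$ has volume at least $m_0$, so it is big. Fix $q\le0$ on $V$ with $\theta+dd^cq\ge\eta_1\omega$, where $\eta_1>0$. Let $m_1$ be the volume of $(\alpha+[\omega])|_V$, and fix $s>0$ with $(1+s)^k(1-m_0/m_1)<1$.

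The envelope of $(\theta+\varepsilon\omega)|_V$ dominates both $u_\varepsilon$ and $q$, and has mass at most $m_1$. So (F6) gives a $(\theta+\varepsilon\omega)$-psh function $h_0$ on $V$ with $h_0+sq\le(1+s)u_\varepsilon$. Take $w_\varepsilon=(h_0+sq)/(1+s)$ and $\eta=s\eta_1/(1+s)$.

**Step 2. Choice of constants.** Fix $\kappa\in(0,1/2]$ with $2\kappa(\theta+\omega)\le\frac\eta8\omega$. With $B$ from Lemma 2, put
$$N=\frac\kappa{3a\varepsilon},\qquad\beta=\frac{k+1}N+2\varepsilon,\qquad b=\frac{2B\beta}\varepsilon.$$
The essential point is that $b$ does not depend on $\varepsilon$.

With respect to $\theta+2\varepsilon\omega$, the mass of $u_{2\varepsilon}$ is $m_V(2\varepsilon)$, and that of $u_\varepsilon$ is at least $m_V(\varepsilon)$. Since $m_0>0$, the ratio $m_V(\varepsilon)/m_V(2\varepsilon)$ tends to $1$. So for small $\varepsilon$, (F6) gives a $(\theta+2\varepsilon\omega)$-psh function $h$ on $V$ with
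$$h+2b\,u_{2\varepsilon}\le(1+2b)u_\varepsilon.$$
Set
$$R=\tfrac12(h+w_\varepsilon)+2\kappa u_\varepsilon+\beta\,\ell|_V.$$
Then $\theta+dd^cR\ge\big(\frac\eta2-\frac\eta8-O(\varepsilon)\big)\omega$.

Now fix $\varepsilon<1/3$ so small that $h$ exists, $\theta+dd^cR\ge\frac\eta4\omega$, $N\ge1$ and $B'/N\le\eta/8$. From here on, constants may depend on $\varepsilon$.

Take $\tau$ from Lemma 2 and replace it by $\min(\tau,d(\cdot,W))$. It is still $1$-Lipschitz and satisfies (11). Inequality (10) now holds with $\ell$ added to its right side. In particular $\tau>0$ on a dense subset of $V$. Wherever $R$ is finite,
$$R\le(1+2\kappa)u_\varepsilon-b(u_{2\varepsilon}-u_\varepsilon)+\beta\ell\le(1+2\kappa)u_\varepsilon+\beta\log\tau+C.\tag{15}$$

**Step 3. Regularization on $V$.** Apply Lemma 3 to $R$ with $\vartheta=\theta-\frac\eta4\omega$. We get $Q\le0$ with $\theta+dd^cQ\ge\frac\eta8\omega$ on $V$. The function $\rho=e^{NQ}$ is Lipschitz, and $Z=\{\rho=0\}$ is a proper analytic subset of $V$.

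Let $y\in V$ with $\tau(y)>0$, and let $z$ be any point of the ambient ball $\mathbb B(y,\tau(y)/2)$. Apply (13) with $t=\tau(y)/2$, and then (15) and (11). Since $\tau\le\frac32\tau(y)$ on this ball and $1+2\kappa\le2$,
$$\begin{aligned}Q(y)&\le(1+2\kappa)\phi_{2\varepsilon}(z)+\Big(\beta-2\varepsilon-\frac kN\Big)\log\tau(y)+C\\&=(1+2\kappa)\phi_{2\varepsilon}(z)+\frac1N\log\tau(y)+C.\end{aligned}$$
Both variable terms on the right are nonpositive. Dropping the first, and using density and continuity, gives
$$\rho\le C\tau\quad\text{on }V.\tag{16}$$
Dropping the second, and using $Q\le0$ and $(1+2\kappa)^{-1}\le1-\kappa$, gives
$$\phi_{2\varepsilon}(z)\ge(1-\kappa)Q(y)-C\qquad\text{for }y\in V,\ z\in\mathbb B(y,\tau(y)/2).\tag{17}$$

**Step 4. Extension to a pinched tube.** Let $p$ be the nearest-point projection onto $V$, defined on a tubular neighbourhood. For small $\gamma>0$, the set
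$$\mathcal T_\gamma=\{z:d(z,V)<\gamma\,\rho(p(z))\}$$
is an open neighbourhood of $V\setminus Z$.

Choose charts with coordinates $(z',z'')$ such that $V\cap U_j=\{z''=0\}$ and the $U_j^1$ cover $V$. Let $p_j(z',z'')=(z',0)$, and put $F_j=Q\circ p_j+K|z''|^2$. Then
$$\theta-\tfrac\eta{16}\omega+dd^cF_j\ge\Big[\theta-\tfrac\eta{16}\omega+p_j^*\big(\tfrac\eta8\omega-\theta\big)\Big]+K\,dd^c|z''|^2.$$
The smooth form in brackets is positive on $TV$. The form $dd^c|z''|^2$ is semipositive, with kernel $TV$ along $V$. So for a large fixed $K$, the right side is positive near $V\cap\overline{U_j^2}$.

For $z\in\mathcal T_\gamma\cap U_j^2$ we have $d(p_j(z),p(z))\le C\gamma\rho(p(z))$. Since $\rho$ is Lipschitz, $\rho(p_j(z))/\rho(p(z))=1+O(\gamma)$. Hence $|F_j-Q\circ p|\le C\gamma$ there. For small $\gamma$, Richberg gluing gives a function $F$ on $\mathcal T_\gamma$ with
$$\theta+dd^cF\ge\tfrac\eta{32}\omega,\qquad|F-Q\circ p|\le1.$$
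By (16), we can fix such a $\gamma$ with $\gamma\rho\le\tau/2$ on $V$.

**Step 5. Gluing with the barrier.** Put $G=(1-3\varepsilon)\phi_{2\varepsilon}+3\varepsilon\psi$. Then $\theta+dd^cG\ge\varepsilon\omega$ on $X$.

Let $z\in\mathcal T_\gamma\setminus\mathcal T_{\gamma/2}$ and $y=p(z)$. Then $d(z,y)<\tau(y)/2\le d(y,W)/2$, so
$$d(z,V\cup W)=d(z,V)\ge\gamma\rho(y)/2.$$
By (14), (17) and $3\varepsilon aN=\kappa$,
$$G(z)\ge\phi_{2\varepsilon}(z)+3\varepsilon\psi(z)\ge(1-\kappa)Q(y)+\kappa Q(y)-C\ge F(z)-C_4,$$
with $C_4$ independent of $z$.

Define $\Phi=\max(G,F-C_4)$ on $\mathcal T_\gamma$, and $\Phi=G$ on $X\setminus(\overline{\mathcal T_{\gamma/2}}\cup Z)$. The two definitions agree on the overlap. The two open sets cover $X\setminus Z$, because $\overline{\mathcal T_{\gamma/2}}\subset\mathcal T_\gamma\cup Z$. Thus
$$\theta+dd^c\Phi\ge\min(\varepsilon,\eta/32)\,\omega\quad\text{on }X\setminus Z.$$
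Since $\Phi$ is bounded above, it extends across the analytic set $Z$ with the same inequality. On $\mathcal T_\gamma$ we have $\Phi\ge Q\circ p-1-C_4$, so $\Phi$ is bounded near each point of $V\setminus Z$. ∎

**Proof of Theorem B.** If $\alpha$ is not big, then $E_{nK}(\alpha)=X$, and $m_X(\varepsilon)\to0$ by (F5). So assume $\alpha$ is big. By (F1), take a Kähler current $\theta+dd^c\psi$ with analytic singularities and polar set $E_{nK}(\alpha)$.

An isolated pole could be removed by replacing $\psi$ near it with $\max(\psi,K|z|^2-C)$, for large $K$ and then large $C$. By (F1), $E_{nK}(\alpha)$ therefore has no isolated points.

Let $V$ be an irreducible component, and suppose $\lim m_V(\varepsilon)>0$. Take an embedded resolution $\pi:\tilde X\to X$ of $V$ by blow-ups with smooth centres, which is an isomorphism over the general point of $V$. Let $\tilde V$ be the strict transform, and let $\tilde\omega\ge\pi^*\omega$ be a Kähler form.

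Adding to $\pi^*\psi$ a small multiple of a suitable function with logarithmic poles along the exceptional divisor gives a Kähler current in $\pi^*\alpha$ with analytic singularities. Its polar set has the form $\tilde V\cup W$, with $W$ analytic and $\tilde V\not\subset W$.

If $\Theta$ competes for $m_V(\varepsilon)$, then $\pi^*\Theta+\varepsilon(\tilde\omega-\pi^*\omega)$ competes for $m_{\tilde V}(\varepsilon)$ and has at least the same mass. So Proposition 4 applies on $\tilde X$. The push-forward of the resulting current is a Kähler current in $\alpha$ whose potential is bounded near a general point of $V$. By (F1), that point is not in $E_{nK}(\alpha)$, a contradiction.

Hence $\lim m_V(\varepsilon)=0$ for every component, and $E_{nK}(\alpha)\subset\mathrm{Null}(\alpha)$. Conversely, if a $k$-dimensional subvariety $V$ is not contained in $E_{nK}(\alpha)$, restricting $\theta+dd^c\psi$ to it shows that $\langle\alpha^k\rangle_{X|V}>0$. ∎

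**Proof of Corollary C.** Suppose a closed positive current $\Theta\in\alpha$ is a Kähler metric on a neighbourhood $U$ of $x$. Every irreducible $V\ni x$ of dimension $k>0$ then satisfies
$$m_V(\varepsilon)\ge\int_{V_{\rm reg}\cap U}\Theta^k>0\qquad\text{for all }\varepsilon>0.$$
By Theorem B, $x\notin E_{nK}(\alpha)=\mathrm{Null}(\alpha)$, and in particular $\alpha$ is big. This gives the "only if" statement and the assertion for $t\ge T$. The "if" statement follows from Theorems A and B. ∎
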